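\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{te}{Theorem}[section]
\newtheorem{lem}[te]{Lemma}
\newtheorem{cor}[te]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[te]{Definition}
\newtheorem{exam}[te]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\one}{\mathbf 1}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sdim}{\operatorname{sdim}}
\newcommand{\res}{\operatorname{res}}

\begin{document}

\begin{center}
{\Large\bf Biholomorphic and Symplectic Invariance of Parshin Residues.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a biholomorphism between smooth affine varieties permutes their non-zero Parshin residues up to rational factors, although it need not extend to any compactification. The same holds for isomorphisms of the underlying Liouville manifolds. In particular, the top weight cohomology of a smooth affine variety and the rational homology of its dual complex are biholomorphic and symplectic invariants. The first part of the article is a theorem on filtered algebras. The second part applies it to wrapped Floer cohomology.
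\end{abstract}

\section{Introduction.}

A smooth affine curve is a compact Riemann surface with finitely many punctures. Integration around a puncture gives the residue of a holomorphic $1$-form there. A biholomorphism between two affine curves extends over the punctures, so it permutes the residues.

Let now $U$ be a smooth connected affine variety of dimension $n$ over $\C.$ The role of the punctures is played by {\it Parshin points} \cite{P}: complete flags of subvarieties on projective models of $U,$ together with a choice of branches. Brylinski and McLaughlin \cite{BrM} expressed residues at flags as periods. Mazin \cite{Maz} used iterated Leray coboundary operators to attach to each Parshin point $P$ a real $n$-torus $\gamma_P\subset U,$ such that
$$
\res_P\omega=\frac{1}{(2\pi i)^n}\int_{\gamma_P}\omega .
$$
The right-hand side makes sense for every holomorphic $n$-form on $U.$

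The integral is topological, but the choice of the cycle uses the algebraic structure. For $n\ge2$ there is no extension theorem to fall back on: the automorphism $(x,y)\mapsto(xe^{xy},ye^{-xy})$ of $(\C^*)^2$ does not act on flags. So one can ask whether the complex manifold $U,$ or just its symplectic geometry, determines which periods are residues. We show that both do.

Recall that $U$ has an underlying Liouville manifold $\widehat U,$ with the same homology. A {\it Liouville isomorphism} is a diffeomorphism which preserves the Liouville forms up to the differential of a compactly supported function.

\begin{te}\label{main}
Let $U$ and $V$ be smooth connected affine varieties of dimension $n.$ Let $f$ be a biholomorphism $U\to V$ or a Liouville isomorphism $\widehat U\to\widehat V.$ Let $P$ be a Parshin point of $U$ with $[\gamma_P]\ne0$ in $H_n(U,\Q).$ Then there are a Parshin point $P'$ of $V$ and a number $c\in\Q^*,$ such that
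$$
f_*[\gamma_P]=c\,[\gamma_{P'}].
$$
\end{te}

For a biholomorphism this gives $\res_Pf^*\omega=c\,\res_{P'}\omega$ for all holomorphic $n$-forms $\omega$ on $V.$ Since the tori $\gamma_P$ span the lowest weight part of $H_n(U,\Q),$ the theorem has consequences in Hodge theory.

\begin{cor}\label{weights}
In the situation of Theorem \ref{main}:
\begin{enumerate}
\item $f^*$ preserves $W_{2n-1}H^n$ and induces an isomorphism $\operatorname{Gr}^W_{2n}H^n(V,\Q)\cong\operatorname{Gr}^W_{2n}H^n(U,\Q);$
\item the dual complexes of simple normal crossings compactifications of $U$ and $V$ have the same rational homology;
\item the group of all biholomorphisms of $U$ and the group of all Liouville automorphisms of $\widehat U$ act on $\operatorname{Gr}^W_{2n}H^n(U,\Q)$ through finite groups.
\end{enumerate}
\end{cor}

\begin{exam}
Both varieties have to be affine. By Serre's example \cite[VI.3]{H}, $(\C^*)^2$ is biholomorphic to the complement of a smooth curve in a ruled surface. In the latter all tori $\gamma_P$ are homologous to zero (Lemma \ref{corners}). In $(\C^*)^2$ they generate $H_2.$
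\end{exam}

\begin{exam}
The theorem fails for diffeomorphisms. Consider the smooth threefold
$$
U=\{x_iy_i=1+x_{i+1},\ i\in\Z/3\}\subset\C^6.
$$
It is the union of the torus $T=(\C^*)^3$ with coordinates $x_i$ and three disjoint divisors $E_i=\{x_i=0\}\cong\C\times\C^*$ with coordinates $(y_i,x_{i-1}).$ Let $t_1,t_2,t_3$ be the standard basis of $H_1(T).$ The Leray coboundary sends the generators of $H_0(E_i)$ and $H_1(E_i)$ to $t_i$ and $\pm t_i\wedge t_{i-1}.$ By the Leray exact sequence, $U$ has the integral homology of $S^3,$ and $H_3(U)$ is generated by the torus of the coordinate flag. The group $\pi_1(U)$ is a quotient of $\pi_1(T),$ so it is trivial. The boundary at infinity is simply connected too, since $U$ has handles of index at most $3.$

By \cite{Sm}, $U$ is obtained from a ball by attaching one $3$-handle. Hence it is diffeomorphic to $S^3\times\R^3,$ that is, to $SL_2(\C).$ But $SL_2(\C)$ is the complement of a smooth divisor in a quadric, so all its Parshin residues vanish.
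\end{exam}

The use of Floer theory at infinity of an affine variety goes back to Seidel \cite{Se}. McLean bounded the growth of symplectic and wrapped Floer cohomology from above in terms of a compactification \cite{M1,M3}. He also proved symplectic invariance results for uniruledness and, in some cases, for the log Kodaira dimension \cite{M2}. The closest work to ours is that of Ganatra and Pomerleano \cite{GP}, who constructed a multiplicative spectral sequence from the strata of a compactification to symplectic cohomology. They proved that it degenerates when certain rational curves are absent or have zero counts. Pomerleano \cite{Pom} treated log Calabi--Yau varieties, including their wrapped Floer cohomology. Our filtration is an open string version of the one in \cite{GP}. For varieties of log general type, biholomorphisms are algebraic \cite{Sa}, so in that case only the symplectic half of Theorem \ref{main} is new.

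For a general $U$ there are two difficulties. The differentials of the spectral sequence are unknown, and the filtration depends on the compactification. We get around both by ring theory. Up to terms of smaller growth, the first page for a Lagrangian $L$ is a product of matrix algebras, one for each zero-dimensional stratum at infinity. The size of the matrices, counted with signs, is the intersection number of $L$ with the torus of the stratum. No differential can change this signed size. Up to a common factor, these sizes can then be read from Goldie ranks in the wrapped Floer ring, without reference to the filtration. This last step is the source of the factor $c$ in Theorem \ref{main}. We do not know whether one can always take $c=\pm1.$

\medskip
\noindent{\bf Structure of the paper.} Section \ref{algebra} is purely algebraic. In Sections \ref{parshin} and \ref{floer} we review Parshin points and wrapped Floer cohomology. In Sections \ref{filtration} and \ref{first page} we construct the spectral sequence and study its first page. Theorem \ref{main} is proved in Section \ref{proof}.

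\section{Goldie ranks of filtered algebras.}\label{algebra}

\subsection{Microlocalization and Goldie's Theorem Reviewed.}

We use two classical results.

\begin{te}[see \cite{AVV}]\label{micro}
Let $B$ be a ring with an exhaustive filtration $0=F_{-1}\subset F_0\subset F_1\subset\dots.$ Let $S$ be a multiplicative set of non-zero central homogeneous elements of $\gr B.$ Then there are a complete separated $\Z$-filtered ring $\widehat B$ and a filtered homomorphism $B\to\widehat B,$ whose associated graded map is the localization $\gr B\to S^{-1}\gr B.$
\end{te}

In a complete filtered ring an element with invertible leading term is invertible, and orthogonal idempotents lift from the associated graded ring.

\begin{te}[Goldie, see \cite{GW}]\label{goldie}
Suppose that a semiprime ring satisfies the ascending chain condition on right annihilators and contains no infinite direct sum of non-zero right ideals. Then it has a semisimple Artinian classical right ring of fractions.
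\end{te}

\subsection{Spectral sequences of almost matrix algebras.}

All algebras are over $\F,$ and $n\ge1$ is fixed. A graded space has a $\Z$-grading, called the {\it level}, and a $\Z/2$-grading, called the {\it parity}. We call it {\it small} if its part of level at most $m$ has dimension $O(m^{n-1}).$

Let $R=\F[z_1,\dots,z_n],$ where the $z_i$ are even and have positive levels. Let $K$ be obtained from $R$ by inverting all non-zero homogeneous elements. Every graded $K$-module is free. For such a module $M$ of finite rank, let $\sdim M$ be the rank of the even part minus the rank of the odd part. A {\it lattice} in $M$ is a finitely generated graded $R$-submodule which spans $M.$ Finitely generated graded torsion $R$-modules are small, and $R$ is not. In particular, the quotient of a lattice by a sublattice is small.

We fix finitely many such pairs $(R_\tau,K_\tau).$ All our algebras come with orthogonal even idempotents $e_1,\dots,e_l$ of level $0,$ whose sum is $1.$

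\begin{df}\label{almost}
An {\it almost matrix algebra} is a graded algebra $E$ with non-negative levels, together with graded homomorphisms $\pi_\tau:E\to Q_\tau=\End_{K_\tau}(M_\tau)$ and graded two-sided ideals $I_\tau\subset E,$ such that:
\begin{enumerate}
\item $M_\tau$ has finite rank, possibly zero, and $\pi_\tau$ maps $I_\tau$ bijectively onto a lattice in $Q_\tau;$
\item $\pi_\tau(I_\sigma)=0$ for $\sigma\neq\tau;$
\item $E/\bigoplus I_\tau$ is small.
\end{enumerate}
Its {\it rank vectors} are $\chi_\tau=(\sdim e_1M_\tau,\dots,\sdim e_lM_\tau)\in\Z^l.$
\end{df}

Since $I_\tau\cap\ker\pi_\tau=0,$ these two ideals annihilate each other. For the same reason, every $s\in I_\tau$ with $\pi_\tau(s)\in R_\tau$ is central in $E.$ If $M_\tau\ne0,$ such elements $s$ form a non-zero ideal of $R_\tau,$ and $Q_\tau$ is the localization of $E$ at the non-zero homogeneous ones. Note also that $\bigcap\ker\pi_\tau$ is small and that $\dim E_m=O(m^{n-1}).$

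\begin{lem}\label{page}
Let $d$ be an odd homogeneous derivation of an almost matrix algebra $E,$ with $d^2=0$ and $de_j=0.$ Then $d$ induces differentials on the $Q_\tau,$ and the maps $H(E)\to H(Q_\tau)$ make $H(E)$ an almost matrix algebra with the same rank vectors. If $d\ne0$ on $Q_\tau,$ then the rank of $M_\tau$ drops.
\end{lem}

\begin{proof}
Fix $\tau$ with $M_\tau\ne0$ and omit it from the notation. The derivation $d$ extends to the central localization $Q.$ It maps the center $K$ to odd central elements, so $dK=0.$ Hence $d=[\delta,\cdot\,]$ for an odd homogeneous $\delta\in Q.$ The element $\delta$ commutes with the $e_j,$ and $\delta^2\in K$ because $d^2=0.$

If $\delta^2=0,$ then $H(Q)=\End_K(M')$ with $M'=H(M,\delta),$ and $\sdim e_jM'=\sdim e_jM.$ If $\delta^2\ne0,$ then $\delta$ is invertible, so $\sdim e_jM=0.$ In this case $d(\delta^{-1}p)=1,$ where $p$ is the projector onto the even part of $M.$ Thus $H(Q)=0,$ and we put $M'=0.$

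It remains to construct the ideals. Choose a non-zero homogeneous $s\in I$ with $\pi(s)\in R,$ and put $J=sI.$ Since $ds\in\ker\pi,$ we have $d(sx)=s\,dx$ for $x\in I.$ So $dJ\subset I,$ and we may identify $J$ and $dJ$ with their images in $Q.$ Let $J_0$ be the space of cycles in $J.$ It is a lattice in the space of cycles of $Q,$ and $dJ$ is a lattice in $dQ.$ Choose a non-zero homogeneous $g\in R$ with
$$
g\,(J_0\cap dQ)\subset dJ.
$$
Let $I'$ be the image of $gJ_0$ in $H(E).$ It is an ideal. It maps onto a lattice in $H(Q),$ and this map is injective by the choice of $g.$ Finally, $\bigoplus_\tau J_\tau$ has small codimension in $E,$ and each $J_0/gJ_0$ is small. Therefore $H(E)/\bigoplus I'_\tau$ is small.
\end{proof}

Let $A$ be a $\Z/2$-graded algebra with an exhaustive filtration $0=F_{-1}\subset F_0\subset\dots.$ Suppose that $\gr A=E_\infty$ for a multiplicative spectral sequence $(E_r,d_r)_{r\ge1},$ where $d_r$ is odd and lowers the level by $r.$ If $E_1$ is an almost matrix algebra, we call these data a {\it presentation} of $A.$

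\begin{lem}\label{limit}
Given a presentation of $A,$ there are graded homomorphisms $\pi_\tau:\gr A\to Q_\tau=\End_{K_\tau}(M_\tau)$ with the same rank vectors as $E_1,$ such that:
\begin{enumerate}
\item $\bigcap\ker\pi_\tau$ is small, and $\dim\gr_mA=O(m^{n-1});$
\item if $M_\tau\ne0,$ there is a central graded subring $S_\tau\subset\gr A,$ possibly without unit, which $\pi_\tau$ identifies with a subring of small codimension in $R_\tau;$ moreover, $\pi_\tau$ is the localization at the non-zero homogeneous elements of $S_\tau.$
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{page}, all pages are almost matrix algebras, and there is an $r_0$ such that $d_r$ vanishes on all $Q_\tau$ for $r\ge r_0.$ Let $N_r\subset E_r$ be the intersection of the kernels of the $\pi_\tau.$ For $r\ge r_0$ we have $\operatorname{im}d_r\subset N_r$ and $N_{r+1}=(N_r\cap\ker d_r)/\operatorname{im}d_r.$ Hence
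$$
\sum_{r\ge r_0}\dim(\operatorname{im}d_r)_{\le m}\ \le\ \dim(N_{r_0})_{\le m}=O(m^{n-1}).
$$
The differentials lower the level. So the ring $Y\subset E_{r_0}$ of permanent cycles has small codimension. The maps $\pi_\tau$ descend from $Y$ to its quotient $\gr A,$ which gives (1).

Put $S_\tau=\{s\in I_\tau\cap Y:\pi_\tau(s)\in R_\tau\}.$ This ring has small codimension in $R_\tau,$ embeds in $\gr A,$ and annihilates $\ker\pi_\tau.$ For a homogeneous $q\in Q_\tau,$ the space $\{g\in R_\tau:gq\in\pi_\tau(I_\tau\cap Y)\}$ has small codimension in $R_\tau.$ So it contains a non-zero homogeneous element of $S_\tau.$ This gives (2).
\end{proof}

\subsection{Independence of the filtration.}

\begin{te}\label{ranks}
The set of lines in $\Q^l$ spanned by the non-zero rank vectors of a presentation depends only on the $\Z/2$-graded algebra $A$ and the idempotents $e_1,\dots,e_l.$
\end{te}

\begin{proof}
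Let $B$ be the ring of $2\times2$ matrices over $A$ with even diagonal entries and odd off-diagonal entries. Put $e_j^+=\operatorname{diag}(e_j,0)$ and $e_j^-=\operatorname{diag}(0,e_j).$ Use the notation of Lemma \ref{limit}, and discard the $\tau$ with $M_\tau=0.$

The localization of $\gr B$ at $S_\tau$ is the ring of even endomorphisms of $M_\tau\oplus\Pi M_\tau,$ where $\Pi$ reverses the parity. It is a product of two matrix algebras over $K_\tau.$ In these two factors the vector
\begin{equation}\label{difference}
(\operatorname{rank}e_j^+-\operatorname{rank}e_j^-)_{j=1,\dots,l}
\end{equation}
equals $\chi_\tau$ and $-\chi_\tau.$ Denote all these factors, for all $\tau,$ by $Q_\alpha.$ Theorem \ref{micro} and lifting of idempotents give a filtered homomorphism
$$
\iota=(\iota_\alpha):B\to\prod_\alpha\widehat Q_\alpha,\qquad\gr\widehat Q_\alpha=Q_\alpha .
$$
Here $\widehat Q_\alpha$ is a matrix algebra over a division ring, in which the $e_j^\pm$ have the same ranks as in $Q_\alpha.$ Let $\mathfrak n=\ker\iota.$ By Lemma \ref{limit}(1), $\gr\mathfrak n$ is small.

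\smallskip
{\it Step 1. The ideal $\mathfrak n$ does not depend on the presentation.} We claim that $b\in\mathfrak n$ if and only if $\dim bX^m=O(m^{n-1})$ for every finite-dimensional subspace $X\subset B$ containing $1.$ The condition is necessary because $\gr\mathfrak n$ is small.

Conversely, let $\iota_\alpha(b)\ne0,$ with leading term $\bar b\in Q_\alpha.$ The corresponding ring $S_\tau$ has small codimension in $R_\tau,$ so it has the same field of fractions. Choose algebraically independent homogeneous $s_1,\dots,s_n\in S_\tau$ and lift them to $b_1,\dots,b_n\in B.$ The images in $\widehat Q_\alpha$ of the elements
\begin{equation}\label{monomials}
b\,b_1^{v_1}\cdots b_n^{v_n},\qquad v\in\Z_{\ge0}^n,
\end{equation}
have linearly independent leading terms $\bar b\,s^v.$ So these elements are linearly independent modulo $\mathfrak n,$ and the claim follows.

\smallskip
{\it Step 2. The ring $B/\mathfrak n$ has a semisimple ring of fractions $G.$} The image of $\gr B$ spans $Q_\alpha$ over its center. So for non-zero homogeneous $\bar a,\bar b\in Q_\alpha$ there is a homogeneous $x\in\gr B$ with $\bar ax\bar b\ne0.$ Therefore each $\iota_\alpha(B)$ is prime, and $B/\mathfrak n$ is semiprime. As a subring of an Artinian ring, it satisfies the chain condition on annihilators.

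For large $m,$ at least $cm^n$ of the elements (\ref{monomials}) lie in $F_m,$ where $c>0$ does not depend on $b.$ On the other hand, $\dim F_m\le Cm^n.$ So a direct sum of non-zero right ideals of $B/\mathfrak n$ has at most $C/c$ summands. Now Theorem \ref{goldie} applies.

\smallskip
{\it Step 3. The map $\iota$ extends to $G.$} Let $b\in F_t$ be a non-zero-divisor modulo $\mathfrak n.$ Then
$$
\dim(bB\cap F_m)\ge\dim F_{m-t}-\dim(\mathfrak n\cap F_{m-t})=\dim F_m-O(m^{n-1}).
$$
So $\gr(bB)$ has small codimension in $\gr B,$ and contains a non-zero homogeneous element of each $S_\tau.$ Hence every $\iota_\alpha(b)$ has a right inverse, and is invertible.

\smallskip
The image of $G$ in $\widehat Q_\alpha$ is a semisimple ring of fractions of a prime ring, so it is simple. Thus each $\iota_\alpha$ factors through one simple factor of $G.$ Every simple factor occurs, since $\iota$ is injective on $G.$ A unital homomorphism of simple Artinian rings multiplies the ranks of all idempotents by the same positive number. Therefore the lines in question are exactly those spanned by the non-zero vectors (\ref{difference}) computed in the simple factors of $G.$ By Step 1, $G$ does not depend on the presentation.
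\end{proof}

\section{Application to Parshin Residues.}

\subsection{Parshin Points and Corner Tori Reviewed.}\label{parshin}

A Parshin point $P$ of $U$ is chosen as follows. Take a normal projective variety birational to $U,$ then a prime divisor on it, then a prime divisor on the normalization of that divisor, and so on down to a point. Let $u_n,\dots,u_1$ be rational functions which restrict to uniformizers of the successive divisors. Up to homology, $\gamma_P$ is the torus $\{|u_i|=\delta_i\}$ along the chosen branch, where $\delta_n\ll\dots\ll\delta_1\ll1$ \cite[Section 3.2]{Maz}. For such radii it lies in any given dense Zariski open set.

Let $U=X\setminus D,$ where $X$ is smooth and projective and $D=\bigcup D_i$ is a simple normal crossings divisor. A {\it corner} is a point $\tau$ at which $n$ components of $D$ meet. Let $T_\tau\subset U$ be the small torus around it.

\begin{lem}\label{corners}
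Every $T_\tau$ is the torus of a Parshin point. Conversely, every class $[\gamma_P]$ is zero or an integer multiple of some $[T_\tau].$
\end{lem}

\begin{proof}
For the first statement take a flag of strata through $\tau.$ For the second, let $g$ be a non-zero rational function. Write $g=u_n^{a_n}g',$ where $g'$ restricts to a non-zero rational function on the first divisor, and use induction on $n.$ This shows that $g=c\,u^a(1+o(1))$ on $\gamma_P,$ for some $c\ne0$ and $a\in\Z^n,$ in the iterated limit of the radii.

Apply this to the ratios of projective coordinates on $X.$ We see that $\gamma_P$ shrinks to a point $y\in X.$ The complement of $D$ in a small polydisc around $y$ retracts onto a torus. This torus is $T_y$ if $y$ is a corner, and has dimension less than $n$ otherwise.
\end{proof}

From now on we choose $X$ so that some divisor $\sum\kappa_iD_i$ with $\kappa_i\in\Z_{>0}$ is ample. This is possible since $U$ is affine.

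\subsection{Wrapped Floer Cohomology Reviewed.}\label{floer}

Let $s$ be the canonical section of $\mathcal O(\sum\kappa_iD_i),$ and choose a positively curved metric. The function $\phi_U=-\log\|s\|$ on $U$ is exhausting and strictly plurisubharmonic, and its critical set is compact \cite[Section 4]{Se}. A large sublevel set with the form $\lambda=-d^c\phi_U$ is a Liouville domain, and $\widehat U$ is its completion. Homotopic Liouville domains have Liouville isomorphic completions \cite[Chapter 11]{CE}. We write $Z$ for the Liouville vector field. A function $H$ is {\it homogeneous} if $ZH=H.$ Our sign convention is $\iota_{X_H}d\lambda=-dH.$

Let $L=L_1\sqcup\dots\sqcup L_l$ be a properly embedded oriented Lagrangian submanifold, such that $\lambda|_L=dg_L$ for a compactly supported function $g_L.$ We call such an $L$ {\it admissible}. Its wrapped Floer cohomology over $\F,$
$$
A(L)=\bigoplus_{j,j'}HW(L_j,L_{j'}),
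$$
is a $\Z/2$-graded algebra, in which the units $e_j\in HW(L_j,L_j)$ are orthogonal idempotents. It is invariant under Liouville isomorphisms and under isotopies through admissible Lagrangians. We use the following facts; see \cite{AS,R} for the general theory.

\smallskip
\noindent{\bf (F1)} Let $H$ be homogeneous outside a compact set, with no time-one chords from $L$ to $L$ there. After a small perturbation, its chords generate a complex $CF(H).$ There are units, products $CF(H)\otimes CF(H)\to CF(2H),$ and continuation maps $CF(H)\to CF(H')$ for $H\le H'$ at infinity. The algebra $A(L)$ is the direct limit of the cohomology groups as the slope of $H$ tends to infinity.

These operations count solutions $u$ of Floer's equation $(du-X_H\otimes\beta)^{0,1}=0$ on strips and triangles, where $\beta$ is a fixed closed $1$-form. In the continuation equation $H$ varies on a fixed compact part of the strip. The almost complex structures are $Z$-invariant at infinity, so that solutions of bounded energy stay in a compact set \cite{BC,BCS}.

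\smallskip
\noindent{\bf (F2)} The action of a chord $\gamma$ is $\int_\gamma(\lambda-H\,dt)+g_L(\gamma(0))-g_L(\gamma(1)).$ The energy of a solution is at most the total action of its inputs minus the action of its output, up to an error from the perturbations. For a linear continuation from $H$ to $H'$ one adds $\sup(H-H').$ In particular, a $C^0$-small compactly supported change of $H$ gives a small interleaving of the cohomology groups in action windows.

\smallskip
\noindent{\bf (F3)} For a union of cotangent fibers in $T^*T^n,$ the algebra $A(L)$ has a basis formed by the homotopy classes of paths between the base points. The product is concatenation \cite{AbS}. A path is even exactly when the two fibers are oriented in the same way.

\smallskip
\noindent{\bf (F4)} Let $W'\subset W$ be a Liouville subdomain. On Lagrangians whose primitives vanish near $\partial W$ and $\partial W',$ the assignment $L\mapsto L\cap W'$ extends to an $A_\infty$ functor of wrapped Fukaya categories \cite{AS}. The induced {\it restriction maps} on cohomology are transitive. They do not change if one adds to $\lambda$ the differential of a function supported in the interior of $W\setminus W'$ (see also \cite{CO,R}).

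\smallskip
\noindent{\bf (F5)} The wrapped Fukaya category of a Weinstein manifold is generated by the cocores of its handles of index $n$ \cite{CDGG,GPS}.

\subsection{The filtration.}\label{filtration}

We use McLean's normal form at infinity (\cite[Theorem 5.20]{M1}; see also \cite[Section 2.1]{GP}). After a deformation of the Liouville structure, tubular neighborhoods of the $D_i$ carry commuting Hamiltonian circle actions which rotate the normal discs. Their moment maps $\mu_i$ vanish on $D_i,$ and on the normal polydiscs of each stratum
$$
\lambda=\sum(\mu_i-\kappa_i/2\pi)\,d\varphi_i,
$$
where the $\varphi_i$ are the angular coordinates.

Put $x_i=1-2\pi\mu_i/\kappa_i$ and $\theta_i=-\kappa_i\varphi_i/2\pi.$ The Hamiltonian vector field $\xi_i=\partial/\partial\theta_i$ of $x_i$ has period $\kappa_i,$ and $Zx_i=\lambda(\xi_i)=x_i.$ Extending by homogeneity, we get the following picture of the complement of the core of $\widehat U.$
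\begin{enumerate}
\item It is covered by $Z$-invariant open sets $O_i,$ on which the homogeneous functions $x_i>0$ are defined. The function $\rho=\max x_i$ is continuous and tends to infinity at infinity, and $O_i=\{x_i>(1-\delta)\rho\}$ for a fixed $\delta>0.$
\item The fields $\xi_i,$ $i\in I,$ generate a free action of a torus $\mathbb T_I$ on $\bigcap_{i\in I}O_i.$
\item The components of the $n$-fold intersections correspond to the corners. Each of them is the product of a cone in $\R^n$ and the torus $\R^n/\Gamma,$ where $\Gamma=\bigoplus\kappa_i\Z,$ and $\lambda=\sum x_i\,d\theta_i$ there. The class $[T_\tau]$ is represented by $\{x=\one\},$ where $\one=(1,\dots,1).$
\end{enumerate}
Let $Y_I$ be the compact set where $x_i=\rho=1$ for all $i\in I.$

\begin{lem}\label{position}
After an admissible isotopy, $g_L=0$ on $\{\rho\ge1/2\},$ and the following holds.
\begin{enumerate}
\item[(a)] The map $(x_i)_{i\in I}:L\to\R^I$ is a submersion at the points of $L\cap Y_I.$
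\item[(b)] For some $b>0,$ the intersection of $L$ with each box $B_\tau=\{\|x-\one\|\le b\}$ is a union of sheets $\{\theta=p\},$ where $p$ runs over a finite set $P_\tau.$
\item[(c)] Only finitely many pairs of distinct points of $L\cap Y_I$ lie in the same $\mathbb T_I$-orbit.
\end{enumerate}
\end{lem}

\begin{proof}
The backward Liouville flow makes $L$ conical on $\{\rho\ge1/2\},$ with $g_L=0$ there. So it suffices to move its Legendrian boundary $\Lambda.$ Condition (a) says that $\Lambda$ is transverse to the submanifolds where the $x_i,$ $i\in I,$ are equal. This holds generically.

Near a point $p\in L\cap T_\tau$ we then have $L=\{\theta=p+\nabla g(x)\},$ where $g$ is homogeneous and vanishes to second order on the ray through $\one.$ Cutting off $g$ near this ray gives (b) and preserves (a). We also translate the sheets slightly, so that distinct points of $P_\tau$ differ in every coordinate.

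Now (c) holds for $|I|=n.$ For $|I|<n,$ there are no pairs as in (c) near the tori $T_\tau.$ By (a), no non-zero combination of the $\xi_i,$ $i\in I,$ is tangent to $L$ along $Y_I.$ So these pairs stay away from the diagonal and form a compact set. In the square of the contact boundary, which has dimension $4n-2,$ they lie in the intersection of $\Lambda\times\Lambda$ with a submanifold of dimension $2n.$ A small perturbation away from the tori $T_\tau$ makes this intersection transverse off the diagonal, and (c) follows.
\end{proof}

For a vector $v$ we write $|v|=\sum v_i.$ An {\it ideal chord} is a point $y\in L\cap Y_I$ together with a vector $v\in\R^I_{\ge0},$ such that $\exp(\sum v_i\xi_i)\,y\in L.$ By (c), the lengths $|v|$ of all ideal chords lie in a set $\Sigma\ni0$ which is a finite union of cosets of $\Z.$

The numbers $a_1+a_2+a_3-a_4,$ with $a_1,\dots,a_4\in\Sigma,$ again form finitely many cosets of $\Z.$ Let $\eta$ be their least non-zero absolute value. Choose a $\Q$-linear map $\psi$ from the $\Q$-span of $\Sigma$ to $\Q$ with $\psi(1)=1,$ so close to the inclusion into $\R$ that it preserves the signs of these numbers. A positive multiple $\ell$ of $\psi$ takes integer values on $\Sigma.$ We call $\ell(a)$ the {\it level} of $a.$

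Next we choose Hamiltonians. Let $\rho_\varepsilon$ be the expectation of $\max t_ix_i,$ where the $t_i$ are independent random variables with a smooth density supported in $[1-\varepsilon,1].$ For small $\varepsilon$ this is a smooth homogeneous convex function of the $x_i.$ It satisfies
\begin{equation}\label{smoothing}
\partial_i\rho_\varepsilon\ge0,\qquad1-\varepsilon\le\sum\partial_i\rho_\varepsilon\le1,\qquad\partial_i\rho_\varepsilon=0\ \text{ if }\ x_i<(1-\varepsilon)\rho .
\end{equation}
Put $H=h(\rho_\varepsilon),$ where $h$ is convex, vanishes on $(-\infty,1],$ and has constant slope $k\notin\Sigma$ on $[1+\varepsilon,\infty).$ Then $X_H=\sum v_i\xi_i,$ where $v=\nabla H(x)$ is constant along the flow.

Below, $o(1)$ refers to $\varepsilon\to0$ with the slopes fixed. The perturbations of the Hamiltonians are $o(1)$ in the $C^1$-norm. On the boxes, the almost complex structures are $o(1)$-close to the flat one.

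By compactness, non-constant chords of $H,$ rescaled to $\rho=1,$ subconverge to ideal chords as $\varepsilon\to0.$ Since $k\notin\Sigma,$ there are no chords with $\rho_\varepsilon\ge1+\varepsilon.$ The remaining chords have action $|v|+o(1).$ So each chord has action $a+o(1)$ for a unique $a\in\Sigma,$ $a\ge0,$ and we give it the level $\ell(a).$

Fix $k_0>0$ outside the $\Q$-span of $\Sigma.$ Let $H_\nu$ have slope $4^\nu k_0,$ with $\varepsilon_\nu\to0$ fast enough, and consider the direct system
$$
H_1\to2H_1\to H_2\to2H_2\to\dots
$$
If $H\to H'$ is one of these arrows, then $H\le H'$ at infinity and $H\le H'+o(1)$ everywhere. By (F2) and the choice of $\eta$ and $\ell,$ the differentials, continuation maps, products and units respect the filtration by levels. So do the usual homotopies expressing their compatibility and associativity, which have at most three inputs. A solution which preserves the level has energy $o(1).$

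The direct limit of the spectral sequences of the $CF(H_\nu)$ is therefore a multiplicative spectral sequence $(E_r,d_r)$ with $E_\infty=\gr A(L).$

\subsection{The first page.}\label{first page}

A path in $B_\tau$ from the sheet $p$ to the sheet $q$ has a {\it winding vector} $\int d\theta\in q-p+\Gamma.$ These vectors form a discrete set. We call the path {\it deep at $\tau$} if it lies in $\{\|x-\one\|\le b/2\}$ and all coordinates of its winding vector are positive.

\begin{lem}\label{confinement}
For small $\varepsilon$ the following holds for the level-preserving solutions which define the differential, the continuation map and the product.
\begin{enumerate}
\item If one input is deep at $\tau,$ then so is the output. For the differential the converse holds too.
\item If all inputs are deep at $\tau,$ then the solution lies in the interior of $B_\tau.$
\end{enumerate}
\end{lem}

\begin{proof}
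Consider a sequence of solutions $u$ with $\varepsilon\to0.$ Their energies tend to $0.$ By (\ref{smoothing}), the Hamiltonian vector fields are uniformly bounded on $B_\tau.$

\smallskip
{\it Step 1. Let $S_0$ be a fixed compact connected part of the domain, or a rectangle of fixed size in a strip-like end. Suppose that $x(u(z))\to a$ for some points $z\in S_0,$ where $\|a-\one\|\le b/2.$ Then $x\circ u\to a$ uniformly on $S_0.$}

Let $S$ be a connected neighborhood of $S_0$ of fixed size. For $0<c<b/4$ consider the function $g=\min(\|x-a\|,2c)$ on $B_\tau,$ extended by the constant $2c$ to $\widehat U.$ It is invariant under the flow of the unperturbed Hamiltonians. Hence $d(g\circ u)\to0$ in $L^2(S).$ By the Poincar\'e inequality, a subsequence of $g\circ u$ converges in measure to a constant.

If the claim fails, then for some $c$ the function $g\circ u$ takes both values $c/2$ and $3c/2$ on $S_0.$ One of them, attained at $z',$ differs from the constant by at least $c/2.$ So the part of the graph of $u$ in a fixed small ball around $(z',u(z'))$ lies over a set of measure $o(1).$ Since the energy is $o(1),$ this part has area $o(1).$

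But the graph is a holomorphic curve with boundary on the product of $L$ and the boundary of the domain. The almost complex structure on $S\times B_\tau$ is uniformly tamed by a fixed product form, because the Hamiltonian vector fields are bounded. This contradicts the monotonicity lemma \cite{Si}, whose constants depend only on the taming bounds and on the flat geometry of the box and the sheets.

\smallskip
{\it Step 2. Suppose that a slice $u(s,\cdot)$ of an end, on which the Hamiltonian is $H,$ is deep. Then $x\circ u\to\one$ on this slice.}

By Step 1 we may assume that $x\circ u\to a$ on a rectangle containing the slice. All slices of the rectangle have the same winding vector $v.$ Since the energy is $o(1),$ the vector $v$ is the mean value of $\nabla H(x\circ u)$ over the rectangle, up to $o(1).$ So $v$ is bounded, and we may assume that it is constant along the sequence.

All $v_i$ are positive, so (\ref{smoothing}) gives $a_1=\dots=a_n\ge1.$ If $a_1>1,$ then (\ref{smoothing}) gives $|v|=k.$ This is impossible, because $|v|\in\Sigma.$ Hence $a=\one.$

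\smallskip
By Step 2, for small $\varepsilon$ the deep slices form an open and closed subset of each end. So if one slice of an end or its limit chord is deep, then all its slices and the limit chord are deep. For the differential this applies to the whole strip, and proves the lemma.

In the other two cases we start from the deep input and apply Step 1 to the compact middle part of the domain. We get $x\circ u\to\one$ there. If there is a second input, the first slice of its end has a winding vector $w$ with $w_i\ge-o(1),$ since $\partial_iH\ge0.$ By discreteness, $w_i\ge0.$ The first slice of the output end has winding vector $v$ or $v+w,$ so it is deep. Both statements follow.
\end{proof}

Thus the chords deep at $\tau$ span a direct summand of the complex $\gr CF(H_\nu).$ The direct limit of its cohomology is a two-sided ideal $I_\tau\subset E_1,$ and the sum of these ideals is direct.

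\begin{lem}\label{ideal}
The ideal $I_\tau$ has a basis $[p,q,v],$ where $p,q\in P_\tau$ and $v\in(q-p+\Gamma)\cap\R^n_{>0}.$ The product is
$$
[p,q,v]\,[q',q'',w]=\begin{cases}[p,q'',v+w]&\text{if }q=q',\\0&\text{otherwise.}\end{cases}
$$
The element $[p,q,v]$ has level $\ell(|v|).$ It is even exactly when $p$ and $q$ have the same sign as intersection points of $L$ and $T_\tau.$
\end{lem}

\begin{proof}
Consider the model $T^*(\R^n/\Gamma)$ with the functions $\pm x_i,$ so that $\rho=\max|x_i|.$ Take the cotangent fibers over $P_\tau,$ oriented like the sheets of $L.$ Choose Floer data of the above kind which agree with ours on $B_\tau.$

In the model, the winding vector is a homotopy invariant, and it is additive under all operations. As in Step 2 above, every chord whose winding vector $v$ has positive coordinates is deep and has action $|v|+o(1).$ So all solutions with such inputs have energy $o(1),$ and by the proof of Lemma \ref{confinement} they lie in $B_\tau.$

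Hence the differentials, continuation maps and products of deep chords count the same solutions in $\widehat U$ and in the model. The lemma follows from (F3).
\end{proof}

\begin{lem}\label{count}
The quotient $E_1/\bigoplus I_\tau$ is small.
\end{lem}

\begin{proof}
We bound the number of chords by a volume, using a Crofton inequality as in \cite{CGG}. Let $N(t)$ be the number of the elements $[p,q,v],$ for all corners, with $|v|\le t.$ It suffices to prove that the part of $E_1(CF(H_\nu))$ which corresponds to actions $a\le t$ has dimension at most $N(t)+Ct^{n-1}$ for $t\ge1$ and $\nu$ large, with $C$ independent of $t$ and $\nu.$ Put $H=H_\nu.$

Choose compactly supported functions $g_1,\dots,g_d$ on $L$ whose differentials span $T^*L$ over $\{\rho\le3\},$ and which are affine functions of $x$ on each sheet of each box. Take a Weinstein neighborhood of $L$ which is standard over the sheets. For $c$ in a small fixed ball in $\R^d,$ let $L^c$ be the graph of $d(\sum c_ig_i).$ In the boxes, $L^c$ consists of translated sheets.

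The part of $E_1$ corresponding to $a\in\Sigma$ is the Floer cohomology in the action window $(a-\eta/4,a+\eta/4).$ It does not change when the ends of the window move by less than $\eta/10.$ By (F2), if the ball is small enough, its identity map factors through the Floer cohomology of the pair $(L,L^c)$ in a nearby window. These windows are disjoint. So we only need to find a $c$ for which the chords from $L$ to $L^c$ of action at most $t+\eta/2$ are non-degenerate and number at most $N(t)+Ct^{n-1}.$ For large $\nu$ these chords start in
$$
L_{(t)}=\{y\in L:\ \rho_\varepsilon(y)\le1+\varepsilon,\ \textstyle\sum\partial_iH(y)\le t+1\}.
$$
The family $L^c$ sweeps out its image submersively over $\{\rho\le3\}.$ So by Sard's theorem they are non-degenerate for almost all $c.$

In a box, a chord between two given sheets with a given winding vector $v$ is a solution of $\nabla H(x)=v.$ The solutions form a convex set, so there is at most one. Counting lattice points in a simplex, we find at most $N(t)+O(t^{n-1})$ chords in the boxes.

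Let $\Omega$ be the image of $L_{(t)}\setminus\bigcup B_\tau$ under the time-one flow of $H.$ By the coarea formula,
$$
\int\#(\Omega\cap L^c)\,dc\le C\operatorname{vol}_n(\Omega).
$$
It remains to show that $\operatorname{vol}_n(\Omega)=O(t^{n-1}).$ The part where $H=0$ has bounded volume. By Lemma \ref{position}(a), the rest of $L_{(t)}\setminus\bigcup B_\tau$ is covered by finitely many fixed charts of $L$ of the following kind. In each chart $H$ depends only on the functions $x_i,$ $i\in I,$ where $|I|\le n-1,$ and these functions are a part of the coordinates.

In such a chart, the flow is the composition of the map $y\mapsto(y,\nabla H)$ with the torus action, which has bounded derivatives. Since $H$ is convex, the volume of the image is bounded by a constant times
$$
\int\det(1+\operatorname{Hess}H)\prod_{i\in I}dx_i .
$$
The map $x\mapsto x+\nabla H(x)$ is injective, again by convexity, and it sends the domain of integration into a cube of side $O(t).$ So the integral is $O(t^{|I|}).$
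\end{proof}

\begin{te}\label{intrinsic}
Let $L\subset\widehat U$ be admissible. Then $A(L)$ has a presentation whose rank vectors are
$$
\chi_\tau=(L_1\cdot T_\tau,\dots,L_l\cdot T_\tau),
$$
where $\tau$ runs over the corners. Consequently, the lines spanned by the non-zero vectors $\chi_\tau$ are determined by the $\Z/2$-graded algebra $A(L)$ and its idempotents $e_j.$
\end{te}

\begin{proof}
Let $R_\tau=\F[z_1,\dots,z_n],$ where $z_i$ has level $\ell(\kappa_i).$ Let $M_\tau$ be the free $K_\tau$-module with the basis $P_\tau,$ where the positive intersection points are even and the negative ones are odd. Choose lifts $\tilde p\in\R^n$ of the points $p\in P_\tau.$ Send $[p,q,v]$ to the matrix unit $E_{pq}$ multiplied by $z^m,$ where $v_i=\tilde q_i-\tilde p_i+\kappa_im_i.$ By Lemma \ref{ideal}, this identifies the ring $I_\tau$ with a lattice in $Q_\tau=\End_{K_\tau}(M_\tau).$ The identification is graded for a suitable choice of levels on $P_\tau,$ because $\ell$ is linear.

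Let $P_\tau\ne\emptyset,$ and let $s\in I_\tau$ correspond to the scalar matrix $z_1\cdots z_n.$ For $a\in E_1$ and $y\in I_\tau$ we have $(as-sa)y=(ay)s-s(ay)=0.$ Since $as-sa\in I_\tau,$ it follows that $s$ is central in $E_1.$ Hence $\pi_\tau(a)=(as)/s$ defines a homomorphism $E_1\to Q_\tau$ which extends the embedding of $I_\tau.$ It kills the other ideals $I_\sigma,$ since $I_\sigma\cap I_\tau=0.$ It sends $e_j$ to the projector onto the span of $L_j\cap T_\tau,$ so $\sdim e_jM_\tau=L_j\cdot T_\tau.$

By Lemma \ref{count}, $E_1$ is an almost matrix algebra. The last statement is Theorem \ref{ranks}.
\end{proof}

\noindent{\bf Remark.} Together with Step 1 of the proof of Theorem \ref{ranks}, this shows that $HW(L,L)$ has Gelfand--Kirillov dimension exactly $n$ whenever $L\cdot\gamma_P\ne0$ for some Parshin point $P.$

\subsection{Invariance of the Residues.}\label{proof}

A biholomorphism need not be compatible with the Liouville structures at infinity. We deal with this by using restriction maps.

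\begin{lem}\label{collar}
Let $W'\subset(W,\lambda)$ be a Weinstein subdomain. Suppose that $\lambda$ is homotopic, through Liouville forms fixed near $W',$ to a form for which $W\setminus W'$ is a collar of $\partial W'.$ Let $L\subset W$ be a properly embedded Lagrangian submanifold with $\lambda|_L=0.$ Then the restriction map $A(L)\to A(L\cap W')$ is an isomorphism.
\end{lem}

\begin{proof}
Moser's argument gives a Liouville isomorphism between the completions of $W$ and $W'$ which is the identity on $W'.$ Under it the two forms differ by the differential of a function which vanishes near $W'$ and at infinity. So $L$ becomes a Lagrangian in the completion of $W',$ whose primitive vanishes near $W'$ and at infinity.

Consider the restriction functor (F4) to $W'$ on the components of this Lagrangian and on the cocores of $W'.$ The cocores are conical outside $W',$ so on them the functor is cohomologically fully faithful. By (F5) they generate. Hence the functor is cohomologically fully faithful on the components of $L$ as well.
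\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{corners}, it suffices to show that $f_*$ identifies the lines spanned by the non-zero classes of corner tori of $U$ with those of $V.$ By Theorem \ref{intrinsic}, this follows once we find admissible $L\subset\widehat U$ and $L'\subset\widehat V,$ such that:
\begin{enumerate}
\item the map $H_n(U,\Q)\to\Q^l,$ $\gamma\mapsto(L_j\cdot\gamma)_j,$ is injective;
\item $L'_j\cdot f_*\gamma=L_j\cdot\gamma$ for all $\gamma$ and $j;$
\item there is a graded isomorphism $A(L)\cong A(L')$ which preserves the $e_j.$
\end{enumerate}

Let $f$ be a Liouville isomorphism. Take for the $L_j$ the cocores of a generic Weinstein structure on $\widehat U,$ and put $L'=f(L).$ Property (1) holds since there are no handles of index greater than $n.$ The other two are clear.

Let $f$ be a biholomorphism, and use it to identify $U$ with $V.$ We have two exhausting strictly plurisubharmonic functions $\phi_U$ and $\phi_V$ with compact critical sets. Following \cite[Chapter 11]{CE}, start from $\phi_U$ and take regularized maxima with rapidly increasing convex functions of $\phi_V,$ $\phi_U$ and $\phi_V$ in turn. This gives a strictly plurisubharmonic function $\phi$ with sublevel sets
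$$
W_1\subset W_2\subset W_3\subset W_4,
$$
where the interior of $W_1$ contains all critical points of $\phi_U$ and $\phi_V.$ The domains $W_1$ and $W_3$ are sublevel sets of $\phi_U,$ and near their boundaries $\phi$ is an increasing convex function of $\phi_U.$ The same holds for $W_2,$ $W_4$ and $\phi_V.$ Each inclusion $W_i\subset U$ is a homotopy equivalence.

After a small perturbation away from the four boundaries, $\phi$ defines a Weinstein structure on $W_4$ whose Liouville field is Morse--Smale. Let $\mathcal L_1,\dots,\mathcal L_l\subset W_4$ be the unstable manifolds of the critical points of index $n$ in $W_1,$ with any orientations, and let $\mathcal L$ be their union. All indices are at most $n,$ so they meet no other stable manifolds. Therefore they are disjoint properly embedded Lagrangian discs, on which $\lambda$ vanishes. They satisfy (1).

Near $\partial W_1$ we have $\phi=h(\phi_U)$ for an increasing convex function $h.$ On $W_3\setminus W_1,$ undo the perturbation and interpolate linearly from $\phi$ to $h(\phi_U).$ The last function has no critical points there. So Lemma \ref{collar} applies to $W_1\subset W_3.$ In the same way it applies to $W_2\subset W_4.$ Thus in the sequence
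$$
A(\mathcal L)\to A(\mathcal L\cap W_3)\to A(\mathcal L\cap W_2)\to A(\mathcal L\cap W_1)
$$
both compositions of two consecutive arrows are isomorphisms. Hence the middle arrow is an isomorphism.

Linear interpolation of the potentials also shows that the completion of $W_3$ is Liouville isomorphic to $\widehat U,$ and that of $W_2$ to $\widehat V.$ These isomorphisms induce the identity on homology. Let $L$ and $L'$ be the images of the completions of $\mathcal L\cap W_3$ and $\mathcal L\cap W_2.$ They satisfy (1), (2) and (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{weights}]
By Deligne's construction of the weight filtration \cite{D}, $W_{2n-1}H^n(U,\Q)$ is the annihilator of the corner tori. This gives (1). For affine $U,$ the reduced rational homology of the dual complex is concentrated in degree $n-1,$ where it is isomorphic to $\operatorname{Gr}^W_{2n}H^n(U,\Q)$ \cite{Pay}. This gives (2).

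For (3), consider the primitive vectors of the lattice $H_n(U,\Z)/\text{torsion}$ which lie on the lines spanned by corner tori. They form a finite set, which spans the dual of $\operatorname{Gr}^W_{2n}H^n(U,\Q).$ By Theorem \ref{main} and Lemma \ref{corners}, both groups permute this set.
\end{proof}

\end{document}
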